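\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Gmk}{\mathbb G_{m,\bar k}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathcal F}
\newcommand{\GGG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\SSS}{\mathcal S}
\newcommand{\HH}{\mathrm H}
\newcommand{\g}{\mathfrak g}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\Swan}{\mathrm{Swan}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
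\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Sato--Tate groups of $\ell$-adic sheaves on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a geometrically simple perverse sheaf on the one-dimensional torus over a finite field, of generic rank $r$ and Euler characteristic $N$, which is not geometrically isomorphic to any of its non-trivial multiplicative translates. We prove that the Tannakian group of $K$ for convolution contains $\SL_N$, $\Sp_N$ or $\SO_N$ as soon as $N>(25r)^6$, with no condition on the characteristic or on the ramification. For $r=1$ the classification is complete: the only other possibilities are $G_2$ and $\Spin_7$, and both are realized by explicit character sums in one variable. It follows that the Mellin transforms of all such sheaves of bounded rank and large conductor have Gaussian absolute moments. The proofs rest on Rojas-Le\'on's local convolution.
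\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field with $q$ elements and characteristic $p$. Let $\FF$ be a geometrically irreducible $\ell$-adic middle extension sheaf of rank $r$ on $\mathbb G_{m,k}$, pure of weight $0$ and not geometrically of Kummer type, with trace function $t_\FF$. Its Mellin transform is the family of exponential sums
$$
S(\chi)=\frac1{\sqrt q}\sum_{x\in k^\star}\chi(x)t_\FF(x),
$$
indexed by the characters $\chi$ of $k^\star$. They are bounded by the Euler characteristic $N$ of $K=\FF[1]$, which is the sum of the Swan conductors of $\FF$ at $0$ and $\infty$ and of its Artin conductors at all other points.

N.~Katz \cite{Kat12}, building on work of O.~Gabber and F.~Loeser \cite{GL}, showed that the distribution of these sums is governed by a reductive group $G\subseteq\GL_N$, the Tannakian group of $K$ for multiplicative convolution. This equidistribution theorem has since been extended to other commutative groups \cite{FFK,Zur26,BS}. In order to apply it one must know $G$.

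That has been achieved one family at a time. Much of \cite{Kat12} is devoted to such computations. The principal tool there is the weight of Frobenius on a fibre functor, which detects the tame part of the monodromy at $0$ and $\infty$; see \cite{Ji} for higher-dimensional tori. Another tool is the evaluation of low moments, used in \cite{FFK} and, for Katz's examples with group $G_2$, in \cite{Zur24}. On abelian varieties of characteristic zero there are general largeness theorems for subvarieties \cite{LS,JKLM}. They depend on T.~Kr\"amer's idea of mapping the representation ring of $G$ to a ring of characteristic cycles \cite{Kra}. We know of no general theorem on $\mathbb G_m$ that allows wild ramification. For the additive Fourier transform the obvious statement is false, since $\LL_{\psi(x^{p^j+1})}$ has rank one and its transform has finite monodromy for every $j$.

In this article we prove such a theorem for $\mathbb G_m$. Say that $G$ is \emph{large} if the derived group of $G^0$ is $\SL_N$, $\Sp_N$ or $\SO_N$. If $K$ is geometrically isomorphic to a non-trivial multiplicative translate of itself then $G^0$ acts reducibly, so we exclude this case. With no further hypothesis, we show that
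$$
N>(25r)^6\quad\Longrightarrow\quad G\text{ is large}
$$
(Theorem \ref{main}), and that the derived group is then $\SL_N$ unless $K$ is self-dual up to translation. If $\FF$ is tame at $0$ and $\infty$, the condition $N>(40r)^2$ suffices. The exponent $2$ cannot be lowered; we do not know whether it is enough in general.

For $r=1$, which covers the mixed character sums $\sum\chi(x)\eta(g(x))\psi(f(x))$ with $f$ and $g$ rational functions, no condition on $N$ is needed. The derived group of $G^0$ is one of
$$
\SL_N,\qquad \Sp_N,\qquad \SO_N,\qquad G_2\ \ (N=7),\qquad \Spin_7\ \ (N=8)
$$
(Theorem \ref{rankone}). The last two occur in every odd characteristic. For instance, if $\chi_2$ is the quadratic character, the group attached to the sums
$$
\sum_{x\neq0,\pm1}\chi(x)\,\chi_2(x^2-1)\,\psi\Bigl(2x^2+2x-\frac2x-\frac2{x^2}-\frac{x-1}{2(x+1)}\Bigr)
$$
is $G_2$ (Proposition \ref{examples}).

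Our starting point is the theorem of A.~Rojas-Le\'on \cite{RL} that the local monodromies of a convolution are determined by those of the factors. It makes the local monodromies into a graded ring, which plays the role of Kr\"amer's ring of cycles. We deduce that the inverse slopes at $0$ and $\infty$ are the weights of a rational cocharacter of $G$, and that the generic rank is a sum of norms of cocharacters. Largeness follows once these cocharacters are known not to be too short. This is the main difficulty, since inverse slopes can be arbitrarily small. We overcome it by showing that a short cocharacter forces the object attached to the Lie algebra of $G$ to have more vanishing cycles at the point $1$ than its rank allows.

Section 2 collects the results we quote. Section 3 studies the ring of local monodromies, and Section 4 constructs the cocharacters. The lower bound on their length is proved in Section 5. Sections 6 and 7 contain the two main theorems, and Section 8 the applications to exponential sums.

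\section{Review of Tannakian groups and local convolution}

Fix a prime $\ell\neq p$ and an isomorphism $\bar\QQ_\ell\cong\CC$. Let $X$ be the group of Kummer sheaves $\LL_\chi$ of finite order on $\Gmk$; it is divisible. Let $\SSS$ be the category of finite direct sums of those simple perverse sheaves on $\Gmk$ which are defined over a finite field and are not of Kummer type. Its simple objects are the punctual sheaves $\delta_s$, for $s\in\bar k^\star$, and shifted irreducible middle extensions $\FF[1]$. By \cite{Laf}, each of them descends to an object which is pure of weight $0$.

For $K,L\in\SSS$ we write $K\ast L$ for the middle convolution. It is the quotient of the perverse sheaf $K\ast_!L$ by a successive extension of Kummer objects, and it preserves purity. With this product $\SSS$ is a semisimple neutral Tannakian category \cite{GL}, \cite[Chapters 2--4]{Kat12}. The unit is $\delta_1$, the dual $K^\vee$ is the pull-back of the Verdier dual by $x\mapsto1/x$, and the dimension is the Euler characteristic.

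The \emph{group of $K$} is the Tannakian group $G$ of the subcategory generated by $K$. A representation $W$ of $G$ corresponds to an object $K_W$, whose generic rank we denote by $r(W)$. We call a simple object $K$ \emph{aperiodic} if $K\ast\delta_s\not\cong K$ for all $s\neq1$.

\begin{thm}[{\cite[Chapter 8]{Kat12}}]\label{components}
The group $G/G^0$ is cyclic of some order $c$ prime to $p$, and its characters correspond to the $\delta_s$ with $s^c=1$. A simple object $K$ is aperiodic if and only if the corresponding representation is irreducible under $G^0$.
\end{thm}

For $m\mid c$, let $G_m$ be the subgroup of index $m$ in $G$ and $[m]$ the $m$-th power map. The tensor functor $[m]_\star$ is restriction to $G_m$. Indeed, $\Hom(\delta_1,[m]_\star L)=\bigoplus_{s^m=1}\Hom(\delta_s,L)$, so the group of $[m]_\star K$ is a reductive subgroup of $G_m$ with the same invariants as $G_m$ in every representation of $G$. Since $[m]_\star$ multiplies generic ranks by $m$, we may define the \emph{normalized rank} $\rho(W)$ of a representation $W$ of $G_m$ as $1/m$ times the generic rank of the corresponding object. It depends only on the restriction of $W$ to $G^0$.

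We now recall local convolution, in the form in which we will use it. Let $B$ be the disjoint union, over $s\in\mathbb P^1(\bar k)$, of the sets of classes of irreducible representations with finite image of the inertia groups $I_s$. For $s=0,\infty$ we keep only the wild ones. Each $U\in B$ has a \emph{degree} and a \emph{size} $|U|$:
$$
\begin{array}{l|c|c}
 & \text{degree} & \text{size}\\ \hline
s=\infty,\ \text{slope } a & 1/a & \Swan(U)\\
s=0,\ \text{slope } a & -1/a & \Swan(U)\\
s\in\bar k^\star & 0 & \mathrm{rank}(U)+\Swan(U)
\end{array}
$$
If $U$ has degree $w\neq0$, its rank is $|w|\cdot|U|$. In particular, \emph{an element of size one has integral degree}.

Let $\Lambda=\bigoplus_{w\in\QQ}\Lambda_w$ be the free abelian group on $B$, graded by the degree, and extend the size to $\Lambda$ linearly. An element is \emph{effective} if its coefficients are non-negative.

For $K=\FF[1]$, let $\loc(K)\in\Lambda$ be the sum of the composition factors of the representations $\FF_{\bar\eta}/\FF_{\bar\eta}^{I_s}$ for $s\in\bar k^\star$, and of the wild parts of $\FF$ at $0$ and $\infty$. These factors have finite image by the local monodromy theorem. Let $\loc(\delta_s)$ be the trivial character of $I_s$. We extend $\loc$ additively and write $\loc(W)$ for $\loc(K_W)$. By the Ogg--Shafarevich formula, $|\loc(K)|$ is the dimension of $K$.

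The tame parts at $0$ and $\infty$ are recorded by Laurent polynomials $P_{K,\chi}=\sum a_iT^i$, for $\chi\in X$. For $i>0$, the coefficients $a_i$ and $a_{-i}$ are the numbers of unipotent Jordan blocks of size $i$ of $K\otimes\LL_{\bar\chi}$ at $\infty$ and at $0$ respectively. The coefficient $a_0$ is fixed by $P_{K,\chi}(1)=\dim K$.

\begin{thm}[Rojas-Le\'on]\label{RL}
Let $K,L\in\SSS$.
\begin{enumerate}
\item $\loc(K\ast L)$ is a biadditive function of $\loc(K)$ and $\loc(L)$.
\item If $\loc(K)\in\Lambda_w$ and $\loc(L)\in\Lambda_{w'}$, then $\loc(K\ast L)\in\Lambda_{w+w'}$.
\item The polynomials $P_{K,\chi}$ have non-negative coefficients, and $P_{K\ast L,\chi}=P_{K,\chi}P_{L,\chi}$.
\end{enumerate}
\end{thm}

Part (1) is the content of \cite[Theorems 4.1, 4.11, 5.1]{RL} on Grothendieck groups. Part (2) summarizes the slope formulas of \cite[Propositions 4.4--4.6]{RL}, together with the fact that different slopes at $0$ and $\infty$ contribute nothing at finite points \cite[Section 5]{RL}. Part (3) is \cite[Proposition 6.1]{RL} and its proof, which is based on \cite[Theorem 16.1]{Kat12}.

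\section{The ring of local monodromies}

For every $U\in B$ there is a simple object $K_U\in\SSS$ with $\loc(K_U)=U$. If $U$ is trivial we take $\delta_s$. Otherwise we take the Katz--Gabber extension of $U$ \cite{Kat86}. It has finite monodromy and at most one other singularity, which is tame; we place it at $0$ if $s=\infty$, and at $\infty$ otherwise.

By Theorem \ref{RL}, convolution therefore makes $\Lambda$ a graded commutative ring. Products of effective elements are effective, the size is a ring homomorphism, and duality induces an involution $x\mapsto\bar x$ which permutes $B$ and reverses degrees. An element $U\in B$ of size one satisfies $U\bar U=1$, so multiplication by $U$ permutes $B$. This applies to the element $\epsilon$ of degree $1$ given by an Artin--Schreier sheaf $\LL_\psi$ at $\infty$.

Let $d:\Lambda\to\ZZ$ be the linear form which sends $U\in B$ to its rank if $U$ is a representation of $I_1$, and to $0$ otherwise. Thus $d(\loc K)$ is the dimension of the space of vanishing cycles of $K$ at $1$. Let $\Omega$ be the compact space of ring homomorphisms $h:\Lambda\to\CC$ such that $h(\bar U)=\overline{h(U)}$ and $|h(U)|\leq|U|$ for all $U\in B$.

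\begin{prop}\label{ring}
\leavevmode
\begin{enumerate}
\item If $x\in\Lambda$ and $h(x)=0$ for all $h\in\Omega$, then $x=0$.
\item The form $d$ is integration against a probability measure on $\Omega$.
\item For every effective $x$ we have $d(x\bar x)\geq|x|$.
\item Let $x\in\Lambda_w$, and let $e$ be a divisor of the denominator of $w$ which is prime to $p$. Then there are $e$ distinct elements $T\in B$ such that $d(T)=1$ and $Tx=x$.
\end{enumerate}
\end{prop}

The proof depends on the following computation. Let $\tau(x)$ denote the coefficient of the unit element in $x$.

\begin{lem}\label{pairing}
Let $U,U'\in B$ be representations of $I_\infty$ of ranks $m,m'$ with the same slope $a$. Then
$$
d(U\bar U')=amm'-\Swan(U\otimes U'^\vee)=\int_0^a\dim\Hom_{I_\infty^u}(U',U)\,du .
$$
Moreover, $\tau(U\bar U')$ is $1$ if $U=U'$ and $0$ otherwise.
\end{lem}

\begin{proof}
Write $K_U=\FF[1]$ and $K_{U'}=\FF'[1]$, and put $C=K_U\ast_!K_{U'}^\vee$ and $L=K_U\ast K_{U'}^\vee$. The stalk $C_t$ is $\mathrm R\Gamma_c(\Gmk,\GGG_t)[2]$, where $\GGG_t$ is the tensor product of $\FF$ with the translate of $\FF'^\vee$ by $t$. Its Euler characteristic is $-\sigma(t)$, where $\sigma(t)=\Swan_\infty(\GGG_t)$.

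For general $t$, the number $d(\loc L)$ is the Euler characteristic of $L_1$ minus that of $L_t$. Since $C$ and $L$ differ by smooth objects, we get $d(U\bar U')=\sigma(t)-\sigma(1)$.

Clearly $\sigma(t)\leq amm'$. To prove equality for general $t$ we may twist $\FF'$ by a Kummer sheaf, as this does not change $\sigma$. We may thus assume that there is no $\chi$ for which $P_{K_U,\chi}$ and $P_{K_{U'}^\vee,\chi}$ are both non-constant. Theorem \ref{RL}(3) then shows that the tame part of $L$ at $\infty$ has rank $|U|m'=amm'$. The generic rank $\sigma(t)$ of $C$ is at least as large. This gives the first equality. The second is the expression of the Swan conductor in terms of the upper ramification filtration.

To compute $\tau$, we descend $K_U$ and $K_{U'}$ to pure objects of weight $0$ over a sufficiently large finite field. For a mixed complex $A$ put
$$
\nu_t(A)=\sum_i(-1)^i\sum_\alpha(1+\mathrm{weight}(\alpha)),
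$$
where $\alpha$ runs over the Frobenius eigenvalues on $\mathcal H^i(A)_t$. By \cite[1.8.4]{Del}, a unipotent Jordan block of size $n$ of $\mathcal H^{-1}(L)$ at $t$ gives an eigenvalue of weight $-n$, so it contributes $n-1$ to $\nu_t(L)$. A summand $\delta_t$ contributes $1$. Hence, for general $t$,
$$
\tau(U\bar U')=\nu_1(L)-\nu_t(L)=\nu_1(C)-\nu_t(C).
$$

Now $C_t=\mathrm R\Gamma_c(\Gmk,\GGG_t)(1)[2]$, with $\GGG_t$ pure of weight $0$ and of finite monodromy. Let $b=\dim\HH^0(\Gmk,\GGG_t)$. The group $\HH^2_c$ has dimension $b$ and weight $2$. The group $\HH^1_c$ has weights $0$ and $1$, and its weight $0$ part has dimension $\dim\GGG_t^{I_0}+\dim\GGG_t^{I_\infty}-b$. Therefore
$$
\nu_t(C)=\dim\GGG_t^{I_0}+\dim\GGG_t^{I_\infty}.
$$
The first term is independent of $t$, because both sheaves are tame at $0$. The second vanishes for general $t$. Indeed, if $U$ is isomorphic to its translate by an element of order $n$, then $U$ descends through $[n]$, so $n$ divides $\Swan(U)$. We conclude that $\tau(U\bar U')=\dim\Hom_{I_\infty}(U',U)$.
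\end{proof}

\begin{proof}[Proof of Proposition \ref{ring}]
(1) and (2). Elements of different degrees are orthogonal for the forms $\tau(x\bar y)$ and $d(x\bar y)$, and both forms are invariant under multiplication by $\epsilon$. So they are determined by Lemma \ref{pairing}. The basis $B$ is orthonormal for the first form, and the second is positive semidefinite.

Complete $\Lambda\otimes\CC$ for the norm $\|\sum n_UU\|=\sum|n_U|\,|U|$. The result is a commutative Banach $\ast$-algebra, on which $\tau$ and $d$ are continuous positive functionals with value $1$ at the unit. By the Bochner--Raikov theorem, both are given by probability measures on its hermitian spectrum $\Omega$. This proves (2). If $x$ vanishes on $\Omega$ then $\tau(x\bar x)=0$, which proves (1).

(3). Since $d$ is non-negative on effective elements, we may assume that $x=U\in B$. Multiplying by a power of $\epsilon$, we may assume that $U$ is a representation of $I_\infty$, say of rank $m$ and Swan conductor $s$. By Lemma \ref{pairing}, the claim is equivalent to
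\begin{equation}\label{swan}
\Swan(\End\,U)\leq(m-1)s .
\end{equation}
We prove \eqref{swan} for all irreducible $U$ with finite image, by induction on the $p$-adic valuation $v$ of $m$. This way of lowering $v$ is borrowed from Henniart \cite{Hen}.

The representation $U$ is induced from an irreducible representation $U_0$ of rank $m_0=p^v$ of a tame extension, and $\Swan(U_0)=s$. The induction of $\End\,U_0$ is a summand of $\End\,U$. Its complement has rank $m(m-m_0)$ and slopes at most $s/m$. So
$$
\Swan(\End\,U)\leq\Swan(\End\,U_0)+(m-m_0)s,
$$
and we are reduced to the case $m=p^v$. This settles $v=0$.

Let $v>0$. We may assume that $s$ is minimal among the twists of $U$ by characters of finite order. Then $m\nmid s$. Otherwise, local class field theory provides a character $\theta\in B$ of $I_\infty$ of slope $s/m$. The effective element $U\bar\theta$ is non-zero and has degree $0$, so it has a component at some point of $\bar k^\star$. After replacing $\theta$ by a translate, this point is $1$. Then $d(U\bar\theta)>0$, and Lemma \ref{pairing} gives $\Swan(U\otimes\theta^{-1})<s$, a contradiction.

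The element $\epsilon U$ has size $s$ and rank $m+s$, and the valuation of $m+s$ is less than $v$. By induction, $d(U\bar U)=d(\epsilon U\,\overline{\epsilon U})\geq s$.

(4). Twisting by $\LL_\chi$ is a tensor autoequivalence of $\SSS$. It induces a graded ring automorphism $\alpha_\chi$ of $\Lambda$ which is the identity on $\Lambda_0$. Put $T_\chi=\alpha_\chi(\epsilon)\bar\epsilon\in B\cap\Lambda_0$. Then $\chi\mapsto T_\chi$ is an injective homomorphism, and $d(T_\chi)=1$ by Lemma \ref{pairing}.

Write $w=m/n$ in lowest terms. Define an action $\beta$ of $X$ on the ring $\bigoplus_{j\in\ZZ}\Lambda_{j/n}$ by
$$
\beta_\chi(y)=T_\chi^{-j}\alpha_{\chi^n}(y)\qquad\text{for }y\in\Lambda_{j/n}.
$$
It fixes $\Lambda_0$ and $\epsilon$, hence every element of integral degree. In particular $\beta_\chi(x)^n=x^n$.

Let $h\in\Omega$. If $h(x)=0$, then $h(\beta_\chi x)=0$. Otherwise $z(\chi)=h(\beta_\chi x)/h(x)$ is an $n$-th root of unity. Since $\beta_{\chi'}$ fixes both $x\bar x$ and $\beta_\chi(x)\bar x$, the map $z$ is a homomorphism. It is trivial because $X$ is divisible. By (1), $\beta_\chi(x)=x$. For $\chi^e=1$ this reads $T_\chi^mx=x$, and (4) follows because $m$ is prime to $e$.
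\end{proof}

\begin{rem}
Exact formulas for the conductor in \eqref{swan} are available through the local Langlands correspondence \cite{BHK}. The identity $\beta_\chi(x)=x$ is a multiplicative relative of the formula for the Katz--Radon transform in \cite{RL2}.
\end{rem}

\section{Cocharacters attached to the local monodromy}

Let $G$ be the group of an object of $\SSS$, and assume until further notice that $G$ is connected. Fix a maximal torus $A$ and a Borel subgroup containing it. For a rational cocharacter $\lambda$ of $A$ and a representation $W$, put
$$
\|\lambda\|_W=\sum_\mu|\pair\mu\lambda|,
$$
where $\mu$ runs over the weights of $W$ with multiplicity.

\begin{thm}\label{cochar}
There exist a dominant rational cocharacter $\lambda_\infty$ and dominant cocharacters $\lambda_\chi$ for $\chi\in X$, almost all zero, such that for every representation $W$ of $G$
$$
\sum_w|\loc(W)_w|\,T^w=\sum_\mu T^{\pair\mu{\lambda_\infty}}\qquad\text{and}\qquad P_{K_W,\chi}=\sum_\mu T^{\pair\mu{\lambda_\chi}}.
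$$
Moreover, with $v$ running over $X\cup\{\infty\}$,
\begin{equation}\label{rank}
r(W)=\sum_v\sum_\mu\max(\pair\mu{\lambda_v},0)=\sum_v\sum_\mu\max(-\pair\mu{\lambda_v},0)=\frac12\sum_v\|\lambda_v\|_W .
\end{equation}
\end{thm}

The $\lambda_\chi$ are a geometric form of Katz's Frobenius tori \cite[Chapter 16]{Kat12}; the new ingredient is $\lambda_\infty$. We obtain both from a lemma on the representation ring $R(G)$.

\begin{lem}\label{kronecker}
Let $\phi:R(G)\to\ZZ[T^\QQ]$ be a ring homomorphism. Suppose that, for every representation $W$, the coefficients of $\phi(W)$ are non-negative with sum $\dim W$. Then there is a rational cocharacter $\lambda$ such that $\phi(W)=\sum_\mu T^{\pair\mu\lambda}$ for all $W$.
\end{lem}

\begin{proof}
Since $R(G)$ is finitely generated, we may rescale the exponents so that $\phi$ has values in $\ZZ[T^{\pm1}]$. Since $R(A)$ is integral over $R(G)$, we can extend $\phi$ to a homomorphism $R(A)\to\overline{\QQ(T)}$. The image $u_\mu$ of a character $\mu$ is integral over $\ZZ[T^{\pm1}]$, and so is its inverse. All the $u_\mu$ are units on one irreducible curve $Y$, finite over $\mathrm{Spec}\,\bar\QQ[T^{\pm1}]$.

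Let $y\in Y$ lie over a root of unity. The $u_\mu(y)$ are non-zero algebraic integers. Under any complex embedding they define a point $g\in A(\CC)$ with $|\Tr(g|W)|\leq\dim W$ for all $W$. Applying this to symmetric powers shows that $\det(1-zg|W)^{-1}$ has no pole in $|z|<1$. So all conjugates of the $u_\mu(y)$ have absolute value at most $1$, and by Kronecker's theorem they are roots of unity.

Thus the image of $(T,u_\mu):Y\to\mathbb G_m^2$ contains infinitely many torsion points. By the theorem of Ihara, Serre and Tate \cite{Lang}, it is a translate of a subtorus by a torsion point. Hence $u_\mu=\zeta_\mu T^{\pair\mu\lambda}$ for a rational cocharacter $\lambda$ and roots of unity $\zeta_\mu$. Setting $T=1$ gives $\sum_\mu\zeta_\mu=\dim W$ for every $W$, so $\zeta_\mu=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cochar}]
The cocharacters exist by Theorem \ref{RL} and Lemma \ref{kronecker}, and we may conjugate them to be dominant. Looking at a faithful representation shows that almost all $\lambda_\chi$ vanish. In the first sum of \eqref{rank}, the term $v=\infty$ is the rank of the wild part of $K_W$ at $\infty$, and the other terms add up to the rank of the tame part. The second sum is the same count at $0$.
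\end{proof}

Write $\lambda=\lambda_\infty$, let $M$ be its centralizer in $G$, and let $W_w$ be the $w$-eigenspace of $\lambda$ in $W$. The next result extends $\loc$ from $G$ to $M$.

\begin{prop}\label{levi}
There is a ring homomorphism $R(M)\to\Lambda$, $Y\mapsto[Y]$, with the following properties.
\begin{enumerate}
\item $[W_w]=\loc(W)_w$ for every representation $W$ of $G$.
\item If $Y$ is a representation of $M$ on which $\lambda$ acts by the scalar $w$, then $[Y]$ is effective of degree $w$ and size $\dim Y$, and $[Y^\vee]=\overline{[Y]}$.
\item For every $h\in\Omega$ there is an element $t_h$ of the maximal compact subgroup of $A$ such that $h([Y])=\Tr(t_h|Y)$ for all $Y$.
\end{enumerate}
In particular, $\pair\mu\lambda\in\ZZ$ for every character $\mu$ of $M$.
\end{prop}

\begin{proof}
Denote by $V(\eta)$ the irreducible representation of $G$ with highest weight $\eta$. Its top $\lambda$-eigenspace is the irreducible representation of $M$ with highest weight $\eta$. Fix a dominant character $\mu$ of $M$ which is positive on all simple coroots outside $M$. The top component $U$ of $\loc(V(\mu))$ has size one, so $|h(U)|=1$ for all $h\in\Omega$.

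Fix $h\in\Omega$, and choose $n\geq1$ such that $n\lambda$ is integral. For $z\in\CC^\star$, the map
$$
W\mapsto\sum_wh(\loc(W)_w)z^{nw}
$$
is a ring homomorphism $R(G)\to\CC$. It is therefore the trace of an element $g(z)\in A$, unique up to the Weyl group. Let $\nu(z)$ be the dominant conjugate of the real cocharacter $\log|g(z)|$, and put $\gamma(z)=n\log|z|\cdot\lambda-\nu(z)$. We claim that $\gamma(z)=0$ for $|z|>1$.

For $|z|>1$ and $\eta$ dominant, the trace of $g(z)$ on $\Sym^jV(\eta)$ is bounded by the dimension of this space times $|z|^{jn\pair\eta\lambda}$. So the eigenvalues of $g(z)$ on $V(\eta)$ are bounded by $|z|^{n\pair\eta\lambda}$, that is, $\pair\eta{\gamma(z)}\geq0$. Hence $\gamma(z)$ is a non-negative combination of simple coroots.

The characteristic polynomial of $z^{-n\pair\mu\lambda}g(z)$ on $V(\mu)$ has coefficients in $\CC[1/z]$. At $z=\infty$ it has the simple root $h(U)$, and all its other roots are zero. This simple root extends to a holomorphic function near $\infty$, bounded by $1=|h(U)|$. By the maximum principle the function is constant, so $h(U)$ is a root for every $z$. It follows that $\pair\mu{\gamma(z)}=0$, so $\gamma(z)$ involves only coroots of $M$. For an invariant inner product we now have $(\gamma,\lambda)=0$ and $(\gamma,\nu)\geq0$. Thus $(\gamma,\gamma)\leq0$, which proves the claim.

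On a suitable small disc in $|z|>1$ we can choose $g(z)$ holomorphic in $z$, with $\log|g(z)|=n\log|z|\cdot\lambda$. Then $g(z)\,(n\lambda)(z)^{-1}$ is a holomorphic map to the compact torus, so it is a constant $t_h$. Comparing powers of $z$ gives $h(\loc(W)_w)=\Tr(t_h|W_w)$ for all $W$ and $w$.

Now let $Y$ be an irreducible representation of $M$ with highest weight $\eta$. Choose $j\geq0$ such that $\eta+j\mu$ is dominant, and define $[Y]$ as $\bar U^j$ times the top component of $\loc(V(\eta+j\mu))$. This element is effective, has the required degree and size, and satisfies (3). The remaining identities hold after applying any $h\in\Omega$, so they hold by Proposition \ref{ring}(1).
\end{proof}

If the group $G$ of $K$ has $c>1$ components, we apply Theorem \ref{cochar} to $[c]_\star K$ and divide the resulting cocharacters of $G^0$ by $c$. Then \eqref{rank} holds for all representations of $G^0$, with $\rho$ in place of $r$. Since $[c]_\star$ multiplies degrees by $c$ and preserves sizes, we still have $\dim W_w=|\loc(W)_w|$ when $W$ is a representation of $G$. Also $P_{[c]_\star K,\chi}=P_{K,\chi^c}$. So each $\lambda_\chi$ has at most $r(V)$ positive and at most $r(V)$ negative eigenvalues on the representation $V$ corresponding to $K$.

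\begin{lem}\label{fixed}
The action of $G/G^0$ on the based root datum of $G^0$ fixes $\lambda_\infty$.
\end{lem}

\begin{proof}
Let $L$ and $L'$ be the objects attached to two $G$-conjugate irreducible representations of $G^0$. Both are summands of $[c]_\star K'$ for one simple object $K'$. By adjunction, $K'$ is a summand of $[c]^\star L$. So $L'$ is a summand of $[c]_\star[c]^\star L=\bigoplus_{\chi^c=1}L\otimes\LL_\chi$, and therefore has the same slopes as $L$. Thus $\lambda_\infty$ has the same eigenvalues on both representations. A dominant cocharacter is determined by its eigenvalues on all representations, so the lemma follows.
\end{proof}

\section{The rank of an adjoint object}

In this section $G$ is a connected simple adjoint group which is the group of an object of $\SSS$. Let $\g$ be its Lie algebra, $\Phi$ its root system and $l$ its rank, and put $R=r(\g)$.

\begin{thm}\label{adjoint}
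\leavevmode
\begin{enumerate}
\item If $\lambda_\chi\neq0$ for some $\chi\in X$, then $l\leq R$.
\item If $G$ is not of type $A$, then $l<4R$.
\item If $G=\PGL_n$ and all $\lambda_\chi$ vanish, then $n\leq R^3$. If moreover the multiplicities of the eigenvalues of $\lambda_\infty$ on $\CC^n$ have no common factor, then $n\leq R$.
\end{enumerate}
In all cases, $R\geq1$ and $|\Phi|\leq\max(64R^2,R^6)$.
\end{thm}

The global input in part (3) is the following observation.

\begin{lem}\label{drop}
If $K=\FF[1]$ is simple of rank $r$ and $\tau(\loc K)>0$, then $d(\loc K)\leq r-1$.
\end{lem}

\begin{proof}
We have $d(\loc K)=r-\dim\FF^{I_1}_{\bar\eta}$. By hypothesis, the unipotent part of the monodromy at $1$ is non-zero, so $\FF_{\bar\eta}^{I_1}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adjoint}]
The object $K_\g$ is simple of dimension greater than one, so it is not punctual. Hence $R\geq1$. By \eqref{rank}, $R=\sum_v\sum_{\beta>0}\pair\beta{\lambda_v}$, so some $\lambda_v$ is non-zero. The bound on $|\Phi|$ follows from (1)--(3), since $|\Phi|\leq4l^2$ in every type.

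(1). Choose a simple root $\alpha$ with $\pair\alpha{\lambda_\chi}\geq1$. Summing the simple roots along the path from $\alpha$ to each node of the Dynkin diagram gives $l$ positive roots. Each contributes at least $1$ to $R$.

(2). By (1) we may assume that $\lambda=\lambda_\infty\neq0$. Choose a simple root $\alpha$ with $\pair\alpha\lambda>0$, and let $\varpi$ be the corresponding fundamental weight. For some $j\leq4$ the weight $j\varpi$ lies in the root lattice, and it is then a character of $M$. Proposition \ref{levi} gives $\pair\varpi\lambda\geq1/4$.

The sum of the positive roots which involve $\alpha$ is $i\varpi$, where $i=2-\sum\pair\beta{\alpha^\vee}$ and $\beta$ runs over the other positive roots. Deleting $\alpha$ from the paths in (1) gives $l-1$ such roots with $\pair\beta{\alpha^\vee}\leq-1$. So $i\geq l+1$, and $R\geq(l+1)/4$.

(3). Let $V_1,\dots,V_s$ be the eigenspaces of $\lambda=\lambda_\infty$ on $\CC^n$, of dimensions $n_1,\dots,n_s$. Here $s\geq2$, and $M$ is the quotient of $\prod\GL(V_i)$ by the scalars.

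The characters of $M$ are the products $\prod\det(V_i)^{a_i}$ with $\sum a_in_i=0$. They form a direct summand of $\ZZ^s$ on which $\lambda$ takes integral values, so $\lambda$ extends to a linear form $(m_1,\dots,m_s)$ with integral coefficients. In other words, we may take the eigenvalue of $\lambda$ on $V_i$ to be $m_i/n_i$. Then
\begin{equation}\label{area}
R=\sum_{i<j}|m_in_j-m_jn_i| ,
\end{equation}
and each term is non-zero.

The $V_i$ are only projective representations of $M$, but we can form $E_i=[\End\,V_i]$ and $D_i=d(E_i)$. Each $E_i$ is effective and contains the unit, so $D_i\geq1$. The element $\loc(\g)_0=\sum E_i-1$ still contains the unit. Lemma \ref{drop} gives
\begin{equation}\label{sumD}
D_1+\dots+D_s\leq R .
\end{equation}

If the $n_i$ have no common factor, some twist $Y_i$ of $V_i$ by determinants is a representation of $M$. Then $D_i=d([Y_i]\overline{[Y_i]})\geq n_i$ by Proposition \ref{ring}(3), so $n\leq R$.

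In general we apply Proposition \ref{ring}(3) to $[V_i\otimes V_j^\vee]$, and obtain $d(E_iE_j)\geq n_in_j$. On $\Omega$ we have $0\leq h(E_i)$ and $h(E_j)\leq n_j^2$. So $d(E_iE_j)\leq n_j^2D_i$ by Proposition \ref{ring}(2). Therefore
\begin{equation}\label{compare}
n_i\leq n_jD_i\qquad\text{for all }i,j.
\end{equation}

It remains to bound one of the $n_j$. Write $n_1=ga$ and $n_2=gb$ with $a,b$ coprime. Exchanging the two indices if necessary, we may assume that $p\nmid a$. Choose integers $x,y$ with $g+xn_1+yn_2=0$. Then
$$
Y=V_1^{\otimes g}\otimes\det(V_1)^x\otimes\det(V_2)^y
$$
is a representation of $M$, and the degree of $[Y]$ is congruent to $m_1/a$ modulo $\ZZ$. Its denominator $e=a/\gcd(a,m_1)$ is prime to $p$.

Let $T$ be one of the $e$ elements given by Proposition \ref{ring}(4), so that $T[Y]=[Y]$. If $h\in\Omega$ and $h(T)\neq1$, then $h(E_1)^g=|h([Y])|^2=0$. By Proposition \ref{ring}(1) we conclude that $TE_1=E_1$. Since $E_1$ contains the unit, it contains each of these $T$. Hence $D_1\geq e$.

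On the other hand, \eqref{area} gives $R\geq g|m_1b-m_2a|\geq g\gcd(a,m_1)$. So $n_1=g\gcd(a,m_1)\,e\leq RD_1$. Combining this with \eqref{compare} and \eqref{sumD},
$$
n\leq n_1\Bigl(1+\sum_{i>1}D_i\Bigr)\leq RD_1(R+1-D_1)\leq\frac{R(R+1)^2}4\leq R^3 .\qedhere
$$
\end{proof}

\section{Objects of large Euler characteristic}

From now on $K=\FF[1]\in\SSS$ is simple and aperiodic, of rank $r$ and dimension $N$. Let $G\subseteq\GL(V)$ be its group and $\g$ the Lie algebra of the derived group of $G^0$. By Theorem \ref{components}, $V$ is an irreducible $\g$-module.

\begin{thm}\label{main}
If $N>(25r)^6$, then $G$ is large. If $\FF$ is tame at $0$ and $\infty$, the same holds for $N>(40r)^2$.
\end{thm}

Let $\g'$ be a simple factor of $\g$, with root system $\Phi$. The elements of $G$ which normalize $\g'$ and act on it by inner automorphisms form a subgroup $G_m$. If $\g'$ has $f$ conjugates under $G$, then $m\leq3f$, since $G/G^0$ is cyclic. The representation $\g'$ of $G_m$ defines an object of $\SSS$ whose group is connected, simple and adjoint. So Theorem \ref{adjoint} applies to $\g'$, with
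\begin{equation}\label{Rm}
R=m\,\rho(\g').
\end{equation}

\begin{lem}\label{norms}
We have $\rho(\g')\leq3r|\Phi|/N$.
\end{lem}

\begin{proof}
By \eqref{rank}, it suffices to show that $\|\lambda\|_V\geq\frac N{3|\Phi|}\|\lambda\|_{\g'}$ for every rational cocharacter $\lambda$.

Let $\mu$ be a weight of $V$ which is non-zero on the Cartan subalgebra of $\g'$. Every orbit of the Weyl group of $\g'$ on $\Phi$ contains a root $\alpha$ with $\pair\mu{\alpha^\vee}\neq0$. For all $w$ in this Weyl group,
$$
|\pair{w\mu}\lambda|+|\pair{ws_\alpha\mu}\lambda|\geq|\pair{w\alpha}\lambda| .
$$
Averaging over $w$, the mean of $|\pair\cdot\lambda|$ on the orbit of $\mu$ is at least half its mean on each orbit of roots. So it is at least $\|\lambda\|_{\g'}/2|\Phi|$.

At least $2N/3$ weights are of this kind. Indeed, $V$ has no $\g'$-invariants, so its zero weight space for $\g'$ embeds in the sum of the weight spaces of the simple roots, and also in the sum for their negatives.
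\end{proof}

We also need the classification of small representations \cite{AVE}. Suppose that $\g$ is simple and $G$ is not large. Let $\iota$ be the ratio of the Killing form of $\g$ to the trace form of $V$. Then $\iota=1$ only for the adjoint representation. The conditions $\iota>1$ and $N<\dim\g$ are equivalent, and up to automorphisms of $\g$ they hold exactly in the following cases:
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l|l}
\g & V & \iota\\ \hline
\sll_n,\ n\geq5 & \wedge^2 & 2n/(n-2)\\
\sll_n,\ n\geq3 & \Sym^2 & 2n/(n+2)\\
\sll_6,\ \sll_7,\ \sll_8 & \wedge^3 & 2,\ \frac75,\ \frac{16}{15}\\
\spp_{2n},\ n\geq3 & \text{primitive part of }\wedge^2 & (n+1)/(n-1)\\
\spp_6 & \text{primitive part of }\wedge^3 & \frac85\\
\so_7,\ \so_9,\ \so_{10},\dots,\so_{14} & \text{spin or half-spin} & 5,\ \frac72,\ 4,\ \frac94,\ \frac52,\ \frac{11}8,\ \frac32\\
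G_2,\ F_4,\ E_6,\ E_7 & N=7,\ 26,\ 27,\ 56 & 4,\ 3,\ 4,\ 3
\end{array}
\end{equation}
In particular, $|\Phi|\leq8N/3$ whenever $\g$ is simple and $G$ is not large.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $G$ is not large. For a simple factor $\g'$, put $\kappa=m|\Phi|/N$. We claim that $\g'$ can be chosen so that $\kappa\leq8$ and $m\kappa\leq41$.

If $\g$ is simple, this follows from $m\leq3$ and $|\Phi|\leq8N/3$. Otherwise $V$ is a tensor product of irreducible representations of the simple factors. Choose $\g'$ so that its representation has the least dimension $n$. Conjugate factors have representations of the same dimension, so $N\geq n^{\max(2,f)}$. Also $|\Phi|\leq n^2$. Thus $\kappa\leq3f/2^{\max(0,f-2)}\leq6$ and $m\kappa\leq9f^2/2^{\max(0,f-2)}\leq41$.

By \eqref{Rm} and Lemma \ref{norms}, $R\leq3\kappa r$. Theorem \ref{adjoint} now gives
$$
N=\frac{m|\Phi|}\kappa\leq\max\bigl(576\,m\kappa\,r^2,\ 729\,m\kappa^5r^6\bigr)\leq729\cdot41\cdot8^4\,r^6<(25r)^6 .
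$$
If $\FF$ is tame at $0$ and $\infty$, then $\lambda_\infty=0$, and we are in case (1) of Theorem \ref{adjoint}. So $|\Phi|\leq4R^2$, and $N\leq36\,m\kappa\,r^2<(40r)^2$.
\end{proof}

The alternative between $\SL_N$ and the other two groups is easy to decide.

\begin{prop}\label{selfdual}
Suppose that $G$ is large and $N>4r$. Then $\g=\sll_N$ if and only if $K^\vee$ is not a multiplicative translate of $K$.
\end{prop}

\begin{proof}
We have $\g\neq\sll_N$ if and only if $V^\vee\cong V\otimes\eta$ for a character $\eta$ of $G$. We must show that such an $\eta$ is punctual. The kernel of $\lambda_\chi$ on $V$ has dimension at least $N-2r>N/2$, which forces $\pair\eta{\lambda_\chi}=0$. The two sums in \eqref{rank} are equal, so $\pair\eta{\lambda_\infty}=0$ as well. Hence $r(\eta)=0$.
\end{proof}

\begin{rem}
We have not tried to optimize the constants in Theorem \ref{main}. The exponent cannot be lowered below $2$, even for tame sheaves. Take $\FF=\LL_{\eta(g(x))}$, where $\eta$ has order greater than $2$ and $g$ is a general polynomial of large degree $n$. Then $\g=\sll_n$ by the results above. The object attached to $\wedge^2V$ is simple and aperiodic, and its group is not large. It has dimension $n(n-1)/2$, and its rank is at most $n-1$ by \eqref{rank}.
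\end{rem}

\section{Objects of rank one}

We keep the notation of the previous section.

\begin{thm}\label{rankone}
Suppose that $r=1$. Then $G$ is large, or $N=7$ and $\g$ is of type $G_2$, or $N=8$ and $V$ is the spin representation of $\g=\so_7$.
\end{thm}

Suppose first that $\FF$ is tame at $0$ or at $\infty$. Then some $\lambda_\chi$ acts on $V$ as a non-zero multiple of $\mathrm{diag}(1,0,\dots,0)$ or of $\mathrm{diag}(1,0,\dots,0,-1)$. By Kostant's theorems \cite[Theorems 1.1, 1.2]{Kat90}, an irreducible semisimple subalgebra of $\sll_N$ which contains the traceless part of one of these matrices is $\sll_N$, $\spp_N$ or $\so_N$. So $G$ is large.

For the rest of the section we assume that $\FF$ has Swan conductors $a>0$ at $\infty$ and $b>0$ at $0$. Then all $\lambda_\chi$ vanish, and $V=V_+\oplus V_0\oplus V_-$. Here $\lambda=\lambda_\infty$ acts on the three summands by $1/a$, $0$ and $-1/b$, and $\dim V_+=a$, $\dim V_-=b$. Let $M$ be the centralizer of $\lambda$ in $G^0$.

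\begin{lem}\label{top}
There is a decomposition $V_+=\bigotimes Y_i$, with the $\dim Y_i$ pairwise coprime, such that the derived group of $M$ acts on $V_+$ as the image of $\prod\SL(Y_i)$. The same holds for $V_-$.
\end{lem}

\begin{proof}
Let $H\subseteq\SL(V_+)$ be the image of the derived group of $M$; it acts irreducibly. Suppose that $H$ fixes a non-zero vector in $V_+^{\otimes j}$. This is a highest weight vector of $V^{\otimes j}$, and its weight $\mu$ is a character of $M$. The character $\mu$ is determined by $j$, $\lambda$ and the highest weight of $V$, so it is fixed by $G/G^0$, by Lemma \ref{fixed}. As $G/G^0$ is cyclic, $V(\mu)$ extends to a representation $W$ of $G$. The top component of $\loc(W)$ has size one and degree $j/a$. Hence $a\mid j$.

A reductive subgroup of $\SL(V_+)$ is the pointwise stabilizer of its invariants in the tensor powers of $V_+$. So $H$ contains the scalars of order dividing $a$.

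Write $V_+=\bigotimes Y_i$ according to the simple factors $H_i\subseteq\SL(Y_i)$ of $H$. The order $z_i$ of the centre of $H_i$ divides $\dim Y_i$, and $a=\prod\dim Y_i$ divides the least common multiple of the $z_i$. So the $\dim Y_i$ are pairwise coprime and equal to the $z_i$. Finally $z_i\leq\mathrm{rank}(H_i)+1\leq\dim Y_i$, and equality forces $H_i=\SL(Y_i)$. For $V_-$, replace $K$ by $K^\vee$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rankone}]
Suppose that $G$ is not large. Let $J$ be the set of simple roots on which $\lambda$ is positive. It meets every simple factor $\g'$, because $\rho(\g')>0$ by \eqref{Rm}.

Write the difference between the highest and the lowest weight of $V$ as $\sum c_\alpha\alpha$, with integers $c_\alpha\geq1$. One can pass from the first weight to the second through weights of $V$, subtracting one simple root at a time. Since $\lambda$ has at most three eigenvalues, $\sum_{\alpha\in J}c_\alpha\leq2$.

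We use Bourbaki's numbering of the roots. For a simple Lie algebra, $c_\alpha=1$ occurs only in the following cases, up to automorphisms \cite{Ser}:
\begin{itemize}
\item[(i)] the standard representation of $\sll_n$, with $\alpha$ arbitrary;
\item[(ii)] the representation $\wedge^j$ of $\sll_n$, for $2\leq j\leq n-2$, with $\alpha$ an end node;
\item[(iii)] the standard representation of $\spp_{2n}$ or $\so_{2n}$, with $\alpha=\alpha_n$;
\item[(iv)] a spin or half-spin representation of $\so_n$, with $\alpha=\alpha_1$.
\end{itemize}
In (ii), the two eigenspaces of the coweight attached to $\alpha$ are the representations $\wedge^{j-1}$ and $\wedge^j$ of $\sll_{n-1}$. In (iv) they are spin or half-spin representations of $\so_{n-2}$. In (iii) and (iv) they have equal dimensions.

\emph{Step 1: $\g$ is simple.} Otherwise $\g=\g'\times\g''$ and $V=V'\otimes V''$, and both factors are in the list. Let $(a',b')$ and $(a'',b'')$ be the dimensions of the upper and lower eigenspaces of $\lambda$ on $V'$ and $V''$. The two gaps between eigenvalues must agree, or $V$ would have four eigenvalues. So both gaps equal $1/a$, and $a'a''=a=b=b'b''$. By \eqref{rank},
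$$
\rho(\g')\leq\frac{a'b'}a=\frac{b'}{a''},\qquad\rho(\g'')\leq\frac{a''b''}a=\frac{a''}{b'} .
$$
If $G$ normalizes each factor, both normalized ranks are positive integers, so $b'=a''$. If $G$ exchanges the factors, then $a'+b'=a''+b''$, and again $b'=a''$. Thus $\rho(\g')\leq1$, and $\gcd(a',b')=1$ by Lemma \ref{top}.

If $a'=b'=1$ then $\g=\so_4$, which we have excluded. So $a'\neq b'$, and the list together with Lemma \ref{top} shows that $\g'=\sll(V')$. The outer automorphism of $\g'$ does not fix the component of $\lambda$ in $\g'$. So $m\leq2$ in \eqref{Rm}, by Lemma \ref{fixed}. Theorem \ref{adjoint}(3) then gives $a'+b'\leq R\leq2$, a contradiction.

\emph{Step 2: $a=b$, and $a\lambda$ is the sum of the fundamental coweights indexed by $J$.} If $\sum_Jc_\alpha=1$, we are in case (ii) with $n\geq5$, or in case (iv) with $n=7$ or $n\geq9$. Both contradict Lemma \ref{top}. So $\sum_Jc_\alpha=2$. If $J$ has one element, the claim is clear. If it has two, we are in case (ii) and $J$ consists of both end nodes. Then $\lambda$ takes the same value on them, or $V$ would have four eigenvalues.

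\emph{Step 3: $\iota$ is an integer.} Let $\g_j$ be the eigenspace of $\lambda$ in $\g$ for the eigenvalue $j/a$, where $j=1,2$. The number $r_j=j\dim\g_j/a$ is the rank of the part of slope $a/j$ of $K_\g$ at $\infty$, so it is an integer. We have $\Tr(\lambda^2|V)=2/a$ and $\Tr(\lambda^2|\g)=2(r_1+2r_2)/a$. Hence $\iota=r_1+2r_2$.

\emph{Step 4: $V$ is not the adjoint representation.} Otherwise $\rho(\g)=1$, and $V_+$ is the abelian nilradical of a maximal parabolic subalgebra. Outside type $A$, the Levi factor acts on such a nilradical by a standard orthogonal representation, by $\Sym^2$, by $\wedge^2$ of $\sll_n$ with $n\geq4$, by a half-spin representation of $\so_{10}$, or by the $27$-dimensional representation of $E_6$. Lemma \ref{top} excludes all of these. It also shows that in type $A$ the two blocks have coprime sizes. So $\g=\sll_n$ with $n\geq3$, and the blocks have different sizes. Then $m=1$ by Lemma \ref{fixed}, and Theorem \ref{adjoint}(3) gives $n\leq1$, a contradiction.

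\emph{Step 5: the remaining cases.} Apart from $G_2$ and $\so_7$, table \eqref{table} has seven entries with $\iota$ integral. For each of them we list the sets $J$ with $\sum_Jc_\alpha=2$. The third column gives the set for which $a\lambda$ is the coroot $\theta^\vee$ of the highest root. The last column gives the other sets, with the dimensions of $V_+,V_0,V_-$ up to reversal.
$$
\begin{array}{l|l|l|l}
\g,\ N & (c_\alpha) & a\lambda=\theta^\vee & \text{other }J\\ \hline
\sll_6,\ 15 & (1,2,2,2,1) & \{1,5\},\ a=4 & \{2\},\{4\}:(1,8,6);\ \ \{3\}:(3,9,3)\\
\sll_6,\ 20 & (1,2,3,2,1) & \{1,5\},\ a=6 & \{2\},\{4\}:(4,12,4)\\
\spp_6,\ 14 & (2,4,2) & \{1\},\ a=4 & \{3\}:(3,8,3)\\
\so_{10},\ 16 & (1,2,3,2,2) & \{2\},\ a=4 & \{4\},\{5\}:(1,10,5)\\
F_4,\ 26 & (2,4,6,4) & \{1\},\ a=6 & \\
E_6,\ 27 & (2,2,3,4,3,2) & \{2\},\ a=6 & \{1\},\{6\}:(1,16,10)\\
E_7,\ 56 & (2,3,4,6,5,4,3) & \{1\},\ a=12 &
\end{array}
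$$
If $a\lambda=\theta^\vee$, then $\dim\g_2=1$, and $r_2=2/a$ is not an integer. Since $a=b$, only the triples $(3,9,3)$, $(4,12,4)$ and $(3,8,3)$ survive. For these, $\g_2=0$ and $\dim\g_1=9,8,6$. So $r(\g)=3,2,2$ respectively, and in each case $r(\g)\leq a$.

In these three cases no outer automorphism of $\g$ fixes both $V$ and $\lambda$. Also $\det V$ has rank zero by \eqref{rank}, so it has finite order. Hence $G=ZG^0$ for a finite group $Z$ of scalars. Let $z$ be the order of $Z\cap G^0$. The character $\zeta g\mapsto\zeta^z$ of $G$ corresponds to some $\delta_s$, and if $t^z=s^{-1}$ then $K\ast\delta_t$ has group $G^0$. So we may assume that $G$ is connected.

The Lie algebra of $M$ surjects onto $\End\,V_+$. By Proposition \ref{levi}, $\loc(\g)-[V_+]\overline{[V_+]}$ is therefore effective. Thus $\loc(\g)$ contains the unit, and $d(\loc\,\g)\geq a$ by Proposition \ref{ring}(3). Lemma \ref{drop} gives $r(\g)>a$, a contradiction.
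\end{proof}

\section{Applications to exponential sums}

Let $\FF$ be a sheaf on $\mathbb G_{m,k}$ as in the introduction, and put $K=\FF(1/2)[1]$. We recall some facts from \cite[Chapters 4--7]{Kat12}.

A character $\chi$ of $k^\star$ is \emph{good} if $\FF\otimes\LL_\chi$ has no inertia invariants at $0$ or $\infty$. At most $2r$ characters are not good. A good $\chi$ determines a Frobenius class $\theta_\chi$ in the arithmetic Tannakian group, which normalizes $G$. Its eigenvalues have absolute value $1$, and its trace is $-S(\chi)$.

Let $W$ be obtained from $V$ by tensor operations, so that $K_W$ is defined over $k$ and is pure of weight $0$. The Mellin transform $S_W(\chi)$ of the trace function of $K_W$ is bounded by $\dim W$, and it equals $\Tr(\theta_\chi|W)$ for good $\chi$. Its mean is the trace of Frobenius on the stalk of $K_W$ at $1$. This stalk is $W^G$ in degree $0$; in degree $-1$ it has dimension at most $r(W)$ and weights at most $-1$. So
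\begin{equation}\label{mean}
\Bigl|\frac1{q-1}\sum_\chi S_W(\chi)-\Tr(\mathrm{Frob}\,|\,W^G)\Bigr|\leq\frac{r(W)}{\sqrt q}.
\end{equation}

\begin{cor}\label{moments}
Suppose that $\FF$ is not geometrically isomorphic to any of its non-trivial multiplicative translates. Suppose also that $N>(25r)^6$, or that $r=1$ and $N\geq9$. Then, for $1\leq j<N/2$,
$$
\Bigl|\frac1{q-1}\sum_\chi|S(\chi)|^{2j}-M_j\Bigr|\leq\frac{7rN^{2j}}{\sqrt q}.
$$
Here $M_j=1\cdot3\cdots(2j-1)$ if $\FF^\vee$ is geometrically isomorphic to the pull-back of $\FF$ by $x\mapsto s/x$ for some $s\in\bar k^\star$, and $M_j=j!$ otherwise.
\end{cor}

\begin{proof}
Take $W=(V\otimes V^\vee)^{\otimes j}$. By Theorems \ref{main} and \ref{rankone}, Proposition \ref{selfdual} and classical invariant theory, $W^\g$ has dimension $M_j$. Since $2j<N$, the normalizer of $\g$ in $\GL_N$ acts trivially on it. By \eqref{rank}, $r(W)\leq2jrN^{2j-1}\leq rN^{2j}$. Replacing $S_W(\chi)$ by $|S(\chi)|^{2j}$ in \eqref{mean} changes the mean by at most $4rN^{2j}/(q-1)\leq6rN^{2j}/\sqrt q$.
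\end{proof}

The numbers $M_j$ are the even absolute moments of a standard real or complex Gaussian variable. Take any sequence of such sheaves, all of the same type, in arbitrary characteristics, with $r$ bounded, $N\to\infty$ and $\log N=o(\log q)$. Then $|S(\chi)|$ converges in law to the absolute value of that Gaussian.

Finally we show that both exceptions in Theorem \ref{rankone} occur. Let $p$ be odd, let $\psi$ be a non-trivial additive character of $k$, and let $\beta,\gamma\in k$ with $\beta\neq0$ and $\beta\neq\gamma$. Put
$$
f(x)=2\Bigl(x^2-\frac1{x^2}\Bigr)+2(\beta-\gamma)\Bigl(x-\frac1x\Bigr)-\frac{\beta^2}2\,\frac{x-1}{x+1}-\frac{\gamma^2}2\,\frac{x+1}{x-1},
$$
and let $\FF$ be $\LL_{\chi_2(x^2-1)}\otimes\LL_{\psi(f)}$, extended by zero at $\pm1$.

\begin{prop}\label{examples}
The group of $\FF[1]$ is $G_2\subseteq\GL_7$ if $\gamma=0$, and $\Spin_7\subseteq\GL_8$ if $\gamma\neq0$.
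\end{prop}

\begin{proof}
The Ogg--Shafarevich formula gives $N=7$ and $N=8$ respectively. A translation which preserves $\FF$ must preserve $\{\pm1\}$, and $f(x)-f(-x)$ has a simple pole at $\infty$. So $K$ is aperiodic. It is self-dual because $f(1/x)=-f(x)$. All characters are good.

Let $\Sigma_j$ be the sum of $\chi_2\bigl(\prod(x_i^2-1)\bigr)\psi\bigl(\sum f(x_i)\bigr)$ over the monic polynomials $P=\prod(x-x_i)\in k[x]$ of degree $j$ with $\prod x_i=1$ and $P(\pm1)\neq0$. It is the mean over $\chi$ of the $j$-th coefficient of the $L$-function of $\FF\otimes\LL_\chi$. By \eqref{mean},
$$
q^{-j/2}\Sigma_j=(-1)^j\,\Tr\bigl(\mathrm{Frob}\,|\,(\wedge^jV)^G\bigr)+O(q^{-1/2})
$$
as $k$ runs through its finite extensions. Below, $e_i$ denotes the $i$-th elementary symmetric function of the roots.

For $j=2$ we have $\Sigma_2=\sum_{e_1}\chi_2(4-e_1^2)=O(1)$. So the invariant bilinear form is symmetric, and $G\subseteq\mathrm O_N$.

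Let $\gamma=0$ and $j=3$. We use the coordinates $u=\prod(x_i-1)=e_1-e_2$ and $v=\prod(x_i+1)=e_1+e_2+2$. Then
$$
\sum(x_i^2-x_i^{-2})=uv,\qquad\sum(x_i-x_i^{-1})=u,\qquad\sum\frac{x_i-1}{x_i+1}=-\frac uv .
$$
Therefore
$$
\Sigma_3=\sum_{u,v\in k^\star}\chi_2(uv)\,\psi\Bigl(\frac{u(2v+\beta)^2}{2v}\Bigr)=\chi_2(2)\,(q-2)\sum_{u\in k^\star}\chi_2(u)\psi(u),
$$
which has absolute value $(q-2)\sqrt q$. So $G$ fixes a non-zero element of $\wedge^3V$, and it cannot contain $\SO_7$. By Theorem \ref{rankone}, $G_2\subseteq G\subseteq\pm G_2$. The element $-1$ has no invariants in $\wedge^3V$, so $G=G_2$.

Let $\gamma\neq0$ and $j=4$. We use the coordinates $u=e_1-e_3$, $y=P(1)$ and $z=P(-1)$. Then $\prod(x_i^2-1)=yz$, $\sum(x_i-x_i^{-1})=u$ and $\sum(x_i^2-x_i^{-2})=u(z-y)/2$. From $P'(1)=2y-u$ and $P'(-1)=-2z-u$ we get
$$
\sum\frac{x_i+1}{x_i-1}=\frac{2u}y,\qquad\sum\frac{x_i-1}{x_i+1}=-\frac{2u}z .
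$$
Hence
$$
\sum f(x_i)=u\Bigl(\frac{(z+\beta)^2}z-\frac{(y+\gamma)^2}y\Bigr).
$$
Summing over $u$, we see that $\Sigma_4$ is $q$ times the sum of $\chi_2(yz)$ over the curve $y(z+\beta)^2=z(y+\gamma)^2$ in $(k^\star)^2$. Outside a bounded number of points this curve is parametrized by $t=(z+\beta)/(y+\gamma)$, with $y=(\gamma t-\beta)/(t^2-t)$ and $z=t^2y$. So $yz$ is a square, and $\Sigma_4=q^2+O(q)$.

Thus $G$ fixes a non-zero element of $\wedge^4V$, and it cannot contain $\SO_8$. By Theorem \ref{rankone}, $G$ lies between $\Spin_7$ and its normalizer in $\mathrm O_8$, which is $\Spin_7$ itself.
\end{proof}

\end{document}
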